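\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Distributed coloring with a near-optimal number of colors]{Distributed coloring of graphs\\ with a near-optimal number of colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\sloppy

\begin{abstract}
We determine, up to a constant factor, how many colors beyond the optimum an efficient distributed algorithm needs when the chromatic number exceeds half the maximum degree $\Delta$. Consider $c$-colorable graphs, and write $c=\Delta+1-k$. Bamas and Esperet proved that a $c$-coloring can be found efficiently in the \textsf{LOCAL} model until $k$ reaches about $\sqrt\Delta$, and not afterwards. We show that past this threshold the right additive error is $\Theta(k^2/\Delta)$. We give a randomized algorithm that uses $c+O(1+k^2/\Delta)$ colors, runs in $\poly(\log\log n)$ rounds, and only needs the closed neighborhoods to be $c$-colorable. Conversely, for some $\eps_0>0$ and all $\sqrt\Delta\ll k\le\Delta/2$, coloring with $c+\eps_0k^2/\Delta$ colors takes $\Omega(n/\Delta^2)$ rounds and is \textsf{NP}-hard.

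We also obtain the optimal constant when only the clique number $\omega$ is bounded. For any fixed $\eps>0$ and large $\Delta$, an algorithm running in $O(\log^3 n)$ rounds saves $\lfloor(\frac12-\eps)(\Delta+1-\omega)\rfloor$ colors over the greedy bound. The factor $\frac12$ is the one in Reed's conjecture; the factor in the algorithm of Bamas and Esperet was $2^{-23}$.
\end{abstract}
\maketitle

\section{Introduction}

Coloring a graph of maximum degree $\Delta$ with $\Delta+1$ colors is a basic task of distributed computing. In the randomized \textsf{LOCAL} model it takes $\poly(\log\log n)$ rounds (see~\cite{HKNT22} and the references therein), and so does finding the $\Delta$-colorings promised by Brooks' theorem~\cite{FHM23}. Most graphs need fewer colors than that. How close to the chromatic number can a fast algorithm get?

The case where no extra color is allowed is well understood. Let $k_\Delta$ be the largest integer $k$ with $(k+1)(k+2)\le\Delta$, so that $\sqrt\Delta-3<k_\Delta<\sqrt\Delta$. Molloy and Reed showed that near $\Delta$, colorability is decided by neighborhoods.

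\begin{thm}[\cite{MR14}]\label{thm:mr}
Let $\Delta$ be sufficiently large and $c\ge\Delta+1-k_\Delta$. A graph of maximum degree at most $\Delta$ is $c$-colorable as soon as all its closed neighborhoods are.
\end{thm}

For $3\le c\le\Delta-1-k_\Delta$, deciding $c$-colorability is \textsf{NP}-complete~\cite{EHK98}. Bamas and Esperet found the corresponding dichotomy for distributed algorithms.

\begin{thm}[\cite{BE19}]\label{thm:be}
Let $\Delta$ be sufficiently large. If $c\ge\Delta+1-k_\Delta$, then $c$-colorable graphs of maximum degree $\Delta$ can be $c$-colored in $O((\log\Delta)^{1/12}\log n)$ rounds with high probability. If $3\le c\le\Delta-1-k_\Delta$, the same task takes $\Omega(n/\Delta)$ rounds.
\end{thm}

Flin, Halld\'orsson, Jakob and Maus~\cite{FHJM26} recently made the upper bound sublogarithmic. These results concern only the top $\sqrt\Delta$ values of $c$. For smaller $c$ they leave open whether one extra color suffices, or whether almost all of the gap between $c$ and $\Delta$ has to be given up. Our main result settles this up to a constant factor, for all $c>\Delta/2$.

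\begin{thm}\label{thm:col}
There is a constant $C$ with the following property. Let $c\le\Delta+1$ and $k=\Delta+1-c$. There is a randomized distributed algorithm that, given a graph of maximum degree at most $\Delta$, either makes some vertex report that its closed neighborhood is not $c$-colorable, or colors the graph with at most
\[
c+C\bigl(1+k^2/\Delta\bigr)
\]
colors. It runs in $\poly(\log\log n)$ rounds w.h.p.
\end{thm}

As usual, w.h.p.\ means with probability $1-O(n^{-\alpha})$ for any fixed $\alpha>0$. Theorem~\ref{thm:col} is also an extension of Theorem~\ref{thm:mr} to every number of colors: the chromatic number exceeds the largest chromatic number $\Delta+1-k$ of a closed neighborhood by $O(1+k^2/\Delta)$. This error is unavoidable, even on graphs that are known to be $c$-colorable.

\begin{thm}\label{thm:sharp}
There are constants $\eps_0,C_0>0$ with the following property. Let $\Delta$ be sufficiently large, $C_0\sqrt\Delta\le k\le\Delta/2$, $c=\Delta+1-k$, and $c'=c+\lfloor\eps_0k^2/\Delta\rfloor$. On graphs of maximum degree at most $\Delta$:
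\begin{itemize}
\item[(a)] any distributed algorithm that finds a $c'$-coloring of every $c$-colorable graph with probability more than $\frac12$ takes $\Omega(n/\Delta^2)$ rounds, for infinitely many $n$;
\item[(b)] it is \textsf{NP}-hard to distinguish $\chi\le c$ from $\chi>c'$.
\end{itemize}
\end{thm}

Thus a constant factor in the additive error separates $\poly(\log\log n)$ rounds from a number of rounds that is linear in $n$ for fixed $\Delta$. The earlier threshold $k\approx\sqrt\Delta$ is the point where this error drops below one.

\medskip

The second result of Bamas and Esperet~\cite[Theorem~1.5]{BE19} assumes only a bound $\omega$ on the clique number. For $\Delta-\omega$ between $2^{59}\log\Delta$ and $\Delta/100$, their algorithm saves $2^{-23}(\Delta-\omega)$ colors. The benchmark here is Reed's conjecture~\cite{Ree98} that $\chi\le\lceil\frac12(\Delta+1+\omega)\rceil$. We match it, up to an arbitrarily small loss in the coefficient, for every value of $\omega$.

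\begin{thm}\label{thm:clique}
For every $\eps>0$ there is $\Delta_0$ with the following property. Let $\Delta\ge\Delta_0$ and $\omega\le\Delta+1$. There is a randomized distributed algorithm that, given a graph of maximum degree at most $\Delta$, either makes some vertex report a clique with more than $\omega$ vertices, or colors the graph with at most
\[
\bigl\lceil(\tfrac12+\eps)(\Delta+1)+(\tfrac12-\eps)\,\omega\bigr\rceil
\]
colors. It runs in $O(\log^3 n)$ rounds w.h.p.
\end{thm}

The constant $\frac12$ is best possible, as one sees by blowing up each vertex of a $5$-cycle into a clique. Our proof does not assume that the coloring exists. Even for existence, the best published coefficient of $\omega$ that we know of is $0.119$, due to Hurley, de Joannis de Verclos and Kang~\cite{HJK22}. We do not prove Reed's conjecture itself.

\medskip

Section~\ref{sec:prel} collects the tools. Theorem~\ref{thm:clique} is proved in Section~\ref{sec:clique}, using Theorem~\ref{thm:col} when $\omega$ is close to $\Delta$. Section~\ref{sec:main}, which does not depend on Section~\ref{sec:clique}, contains the proofs of Theorems~\ref{thm:sharp} and~\ref{thm:col}. Section~\ref{sec:conc} discusses what remains open.

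\section{Preliminaries}\label{sec:prel}

\subsection{Distributed computing}

In the \textsf{LOCAL} model the input graph $G$ is also the communication network. In each round, every vertex may send an arbitrary message to each neighbor, and local computation is free. The vertices have distinct identifiers and private random bits. They know the number $n$ of vertices, the degree bound $\Delta$, and the parameter $c$ or $\omega$. Some algorithms will be run on auxiliary graphs whose vertices and edges correspond to sets of bounded diameter in $G$. This costs a constant factor in the number of rounds.

Given a partition of $V(G)$ into clusters, a \emph{boundary vertex} is a vertex with a neighbor in another cluster. We use the clustering of Miller, Peng and Xu.

\begin{thm}[\cite{MPX13}]\label{thm:mpx}
For $0<\xi<1$ there is a random partition of $V(G)$ in which each vertex is a boundary vertex with probability at most $\xi$. W.h.p.\ its clusters have diameter $O(\xi^{-1}\log n)$ and it is computed in that many rounds.
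\end{thm}

\subsection{Vertex coloring}

We write $[q]=\{1,\dots,q\}$. All colorings, partial or not, are proper. An uncolored vertex is called a \emph{hole}.

\begin{thm}[\cite{HKNT22}]\label{thm:list}
If each vertex of a graph has a list with more colors than it has neighbors, then a coloring from these lists can be found in $\poly(\log\log n)$ rounds w.h.p.
\end{thm}

We use this as follows. Let $U$ be a set of holes and give each $u\in U$ a set of allowed colors. Suppose that the number of allowed colors appearing on the neighbors of $u$, plus the number of neighbors of $u$ in $U$, is less than the number of allowed colors. Then the coloring extends to $U$ by Theorem~\ref{thm:list}. We say that $U$ is colored \emph{greedily}.

\subsection{Probabilistic tools}

Consider $O(n)$ bad events, each determined by some of a family of independent random variables. The \emph{dependency degree} is the largest number of other events with which an event shares a variable.

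\begin{thm}[\cite{FGHMN26}]\label{thm:lll}
If the dependency degree is at most $D\ge2$ and every bad event has probability less than $D^{-1000}$, then an assignment avoiding all bad events can be found in $\poly(\log\log n)$ rounds on the dependency graph, w.h.p.
\end{thm}

Besides Azuma's inequality and the usual Chernoff bounds, we need the following variant, whose proof is the standard one.

\begin{thm}[see \cite{PS97}]\label{thm:chernoff}
Let $X_i$ be $\{0,1\}$-valued random variables such that $\Pr(X_i=1\text{ for all }i\in I)\le\prod_{i\in I}\theta_i$ for every $I$. Let $a_i\in[0,1]$ and $\mu\ge\sum_i a_i\theta_i$. Then for $0<x\le1$,
\[
\Pr\Bigl(\sum_i a_iX_i\ge(1+x)\mu\Bigr)\le e^{-x^2\mu/3}.
\]
\end{thm}

\subsection{The dense decomposition}

The following decomposition goes back to Reed~\cite{Ree98}; see also~\cite{MR02}.

\begin{lem}[{\cite[Lemma~2.6]{BE19}}]\label{lem:decompo}
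For $d\le\Delta/100$, one can partition $V(G)$ in $O(1)$ rounds into a set $S$ and some \emph{dense components} so that the following hold for every dense component $X$.
\begin{itemize}
\item[(D1)] $\Delta-8d\le|X|\le\Delta+4d$.
\item[(D2)] At most $8d\Delta$ edges leave $X$.
\item[(D3)] A vertex of $G$ has at least $3\Delta/4$ neighbors in $X$ if and only if it belongs to $X$.
\end{itemize}
Moreover, the neighborhood of each vertex of $S$ induces at most $\binom\Delta2-d\Delta$ edges.
\end{lem}

The vertices of $S$ are called \emph{sparse}. By (D1) and (D3), dense components have diameter at most $2$.

\section{Graphs with small clique number}\label{sec:clique}

Throughout this section, $0<\eta<1/10$ is a constant, $\Delta$ is sufficiently large in terms of $\eta$, and $G$ has clique number at most $\omega\le\Delta+1$. Partial colorings use
\[
q=\lceil(\Delta+\omega)/2+\eta\Delta\rceil
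\]
colors. Given lists $L(v)\subseteq[q]$, an \emph{$L$-augmentation} of a partial coloring $\phi$ is a partial coloring $\psi$ with fewer holes, such that each vertex $v$ on which $\psi$ and $\phi$ differ is a hole of $\psi$ or has $\psi(v)\in L(v)$. Its \emph{size} is the number of these vertices. We omit $L$ when all lists are $[q]$.

The algorithm first removes all small augmentations, and then disperses the holes.

\begin{lem}\label{lem:opt}
For every constant $s$, a partial coloring with no augmentation of size at most $s$ can be found in $O(\log^3n)$ rounds w.h.p.
\end{lem}

\begin{lem}\label{lem:spread}
There is a constant $s=s(\eta)$ such that a partial coloring with no augmentation of size at most $s$ can be turned, in $\poly(\log\log n)$ rounds w.h.p., into one in which every vertex is adjacent to at most $\eta\Delta$ holes.
\end{lem}

We derive Theorem~\ref{thm:clique} before proving the two lemmas.

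\begin{proof}[Proof of Theorem~\ref{thm:clique}]
Cliques are visible after $O(1)$ rounds, so assume that none has more than $\omega$ vertices. We may assume that $\eps<1/2$ and that the constant $C$ of Theorem~\ref{thm:col} is at least $1$. Let $g=\Delta+1-\omega$. It suffices to use $\frac12(\Delta+1+\omega)+\eps g$ colors.

Suppose that $g\ge\eps\Delta/(2C)$. Apply Lemmas~\ref{lem:opt} and~\ref{lem:spread} with $\eta=\eps^2/(6C)$, and color the holes greedily with $\lfloor\eta\Delta\rfloor+1$ new colors. This uses at most $\frac12(\Delta+\omega)+3\eta\Delta$ colors, and $3\eta\Delta\le\eps g$.

Now suppose that $g<\eps\Delta/(2C)$. In a closed neighborhood, take a maximal set of disjoint non-edges. The remaining vertices form a clique, so the neighborhood can be colored with $c=\lfloor\frac12(\Delta+1+\omega)\rfloor$ colors. Let $k=\Delta+1-c\le g$. If $k\le k_\Delta$, Theorems~\ref{thm:mr} and~\ref{thm:be} give a $c$-coloring. Otherwise $g>k_\Delta$ is large, and Theorem~\ref{thm:col} gives a coloring with at most $c+C+Cg^2/\Delta\le c+\eps g$ colors.
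\end{proof}

The proof of Lemma~\ref{lem:opt} follows an idea of Balliu et al.~\cite{BBD25}: optimize repeatedly inside random clusters, charging a slowly increasing price for each change.

\begin{proof}[Proof of Lemma~\ref{lem:opt}]
Let $f(\phi)$ be the number of holes of $\phi$, and $\dist(\phi,\psi)$ the number of vertices on which $\phi$ and $\psi$ differ. For $\beta\ge0$ define
\[
\Psi_\beta(\phi)=\max_\psi\,\bigl\{f(\phi)-f(\psi)-\beta\,\dist(\phi,\psi)\bigr\}\ge0,
\]
where $\psi$ ranges over all partial colorings. Let $R=\lceil(\alpha+1)\log_2n\rceil$, $\xi=1/(2sR)$, and $\beta_i=i\xi$. Start with the empty coloring $\phi_0$.

In step $i=1,\dots,R$, apply Theorem~\ref{thm:mpx} with parameter $\xi/2$. Let $\phi_i$ minimize $f(\phi_i)+\beta_i\dist(\phi_{i-1},\phi_i)$, subject to the condition that each boundary vertex keeps its value from $\phi_{i-1}$ or becomes a hole. Under this condition no edge between clusters can become monochromatic, so each cluster solves its part separately. The $R$ steps take $O(R\,\xi^{-1}\log n)=O(\log^3n)$ rounds w.h.p.

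Fix $\phi_{i-1}$, let $\psi^*$ attain $\Psi_{\beta_i}(\phi_{i-1})$, and let $Z$ be the set on which $\psi^*$ and $\phi_{i-1}$ differ. Then
\[
\Psi_{\beta_{i-1}}(\phi_{i-1})\ge\Psi_{\beta_i}(\phi_{i-1})+\xi|Z|\ge\xi|Z|.
\]
Let $b$ be the number of boundary vertices in $Z$. Uncoloring them in $\psi^*$ gives a candidate for $\phi_i$. Hence, for every $\psi$,
\[
f(\phi_i)+\beta_i\dist(\phi_{i-1},\phi_i)\le f(\psi^*)+\beta_i|Z|+b\le f(\psi)+\beta_i\dist(\phi_{i-1},\psi)+b.
\]
By the triangle inequality, $\Psi_{\beta_i}(\phi_i)\le b$. As $\Exp\,b\le\xi|Z|/2$, the expectation of $\Psi_{\beta_i}(\phi_i)$ halves at each step, and ends at most $n2^{-R}\le n^{-\alpha}$. Since $\beta_R=1/(2s)$, an augmentation of $\phi_R$ of size at most $s$ would give $\Psi_{\beta_R}(\phi_R)\ge\frac12$. Markov's inequality completes the proof.
\end{proof}

The idea behind Lemma~\ref{lem:spread} is a comparison of degrees. A hole that sees all $q$ colors sees at least $2q-\Delta>\omega$ of them exactly once. It can take such a color, and the neighbor that had it becomes the hole. If two non-adjacent holes could move to the same vertex, they could both take its color, which would be an augmentation. So there are more than $\omega$ ways out of a vertex and essentially at most $\omega$ ways in, and holes that move at random thin out. This count is the one behind Fajtlowicz's bound on the independence number~\cite{Faj78} and the fractional version of Reed's conjecture~\cite{MR02}. The moves are the lonely edges of Rabern, whose Lonely Path Lemma~\cite{Rab07} is a precursor of Claim~1 below.

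Fix $\phi$ and lists $L$. Write $u\to y$ if $\phi(y)\in L(u)$ and $y$ is the only neighbor of $u$ with color $\phi(y)$. A \emph{chain} of length $t\ge0$ is a sequence $u_0\to u_1\to\dots\to u_t$ in which $u_0$ is a hole and $u_1,\dots,u_t$ have distinct colors. Its \emph{end} is $u_t$. To \emph{shift} it is to give each $u_i$ with $i<t$ the color $\phi(u_{i+1})$, and to make $u_t$ a hole.

Two arcs $x\to z$ and $x'\to z'$ \emph{clash} if $\phi(z)=\phi(z')$ and $x,x'$ are adjacent. Two chains are \emph{compatible} if they are vertex-disjoint and no arc of one clashes with an arc of the other. Shifting any family of pairwise compatible chains gives a partial coloring with the same number of holes. Indeed, when $x$ takes the color of $z$, the vertex $z$ gives up this color and no neighbor of $x$ acquires it.

Fix a constant $\ell$ with $(1-\eta/2)^{\ell-1}\le\eta/40$, and let $\kappa=2(\ell+1)^2/\eta$.

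\begin{lem}\label{lem:chains}
Suppose that all lists have at least $q-\eta\Delta/4$ colors and that $\phi$ has no $L$-augmentation of size at most $2\ell+1$. Then each hole can compute in $O(1)$ rounds a probability distribution on the chains of length $\ell$ starting at it, so that the following hold, where the \emph{weight} of a chain is its probability.
\begin{itemize}
\item[(a)] The chains ending at any given vertex have total weight at most $\eta/20$.
\item[(b)] The chains incompatible with any given chain of length at most $\ell$ have total weight at most $\kappa$.
\end{itemize}
\end{lem}

\begin{proof}
Let $a=\lceil\omega+\eta\Delta\rceil$, so that $\omega/a\le1-\eta/2$ and $\Delta/a\le1/\eta$. Consider a chain of length less than $\ell$ with end $u$. Each color of $L(u)$ that is not on the chain appears in $N(u)$, since otherwise we could shift the chain and give this color to $u$. Hence at least $2(q-\eta\Delta/4-\ell)-\Delta\ge a$ of these colors appear exactly once in $N(u)$, and each of them extends the chain by one arc.

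Starting from the holes, repeatedly select the $a$ extensions with the smallest colors. Give each selected chain of length $t$ the weight $a^{-t}$; other chains are ignored in the families below. Note that the extensions of a chain to any given length have the same total weight as the chain itself. Write $P^-$ for the chain $P$ without its end.

Call a family of chains of the same length \emph{cohesive} if any two compatible members have adjacent ends. Let $\Theta_t$ be the largest weight of a cohesive family of length $t$. Clearly $\Theta_0\le\omega$.

\medskip
\noindent{\bf Claim 1.} \emph{Let $1\le t\le\ell$. A cohesive family $\mathcal F$ of length $t$ whose ends all have the same color has weight at most $\Theta_{t-1}/a$.}
\medskip

Let $i$ be that color. The map $P\mapsto P^-$ is injective on $\mathcal F$, so it suffices to show that its image is cohesive. Suppose that $P_1^-$ and $P_2^-$ are compatible and have non-adjacent ends $u_1,u_2$. Neither contains a vertex of color $i$. If $P_1$ and $P_2$ have distinct ends, then they are compatible. But their ends are non-adjacent, which is impossible. So they have the same end $y$. Shift $P_1^-$ and $P_2^-$, uncolor $y$, and give color $i$ to both $u_1$ and $u_2$. This is an $L$-augmentation of size at most $2t+1$, a contradiction. Claim~1 follows.

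Let $\mu_t(y)$ be the weight of the chains of length $t$ ending at $y$. No two of them are compatible, so Claim~1 gives
\begin{equation}\label{eq:mu}
\mu_t(y)\le\Theta_{t-1}/a\qquad(1\le t\le\ell).
\end{equation}

\noindent{\bf Claim 2.} \emph{Suppose that $t\le\ell$ and $\mu_j\le1$ for all $j\le t$. Then for every chain $P$ of length at most $\ell$, the chains of length $t$ incompatible with $P$ have weight at most $\kappa$.}
\medskip

Those having a given vertex of $P$ in a given position have weight at most $1$. Those whose arc in a given position clashes with a given arc of $P$ have weight at most $\Delta/a$, since there are at most $\Delta$ choices for the tail and the color is prescribed. The total is at most $(\ell+1)^2+\ell^2/\eta\le\kappa$, which proves Claim~2.

\medskip

We now prove by induction on $t\le\ell$ that
\begin{equation}\label{eq:theta}
\Theta_t\le(1-\eta/2)^t\,\omega+6\kappa/\eta^2.
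\end{equation}
The right-hand side is at most $a$. So in the induction step, \eqref{eq:mu} shows that Claim~2 applies to all lengths up to $t$.

Let $\mathcal F$ be a non-empty cohesive family of length $t\ge1$. Call a vertex \emph{heavy} if the members of $\mathcal F$ ending at it have weight more than $2\kappa/a$. Let $u_1,u_2$ be heavy vertices with different colors. Choose $P_1,P_2\in\mathcal F$ ending at $u_1,u_2$, independently and uniformly at random. As their ends have different colors, they can be incompatible only if $P_1^-$ is incompatible with $P_2$, or $P_2^-$ with $P_1$. Given $P_2$, the choices of $P_1$ for which the first event occurs have weight at most $\kappa/a$, by Claim~2. So each event has probability less than $\frac12$. Some pair is therefore compatible, and $u_1,u_2$ are adjacent.

It follows that at most $\omega$ colors appear on heavy vertices. By Claim~1, the members of $\mathcal F$ with a heavy end have weight at most $\omega\,\Theta_{t-1}/a$. To bound the rest, fix $P_0\in\mathcal F$. The members incompatible with $P_0$ have weight at most $\kappa$. All others end at one of the at most $\Delta$ neighbors of the end of $P_0$. Hence
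\[
\Theta_t\le\frac\omega a\,\Theta_{t-1}+\kappa+\Delta\cdot\frac{2\kappa}a\le\Bigl(1-\frac\eta2\Bigr)\Theta_{t-1}+\frac{3\kappa}\eta,
\]
which gives \eqref{eq:theta}. Part (b) is now Claim~2. Part (a) follows from \eqref{eq:mu} and \eqref{eq:theta}, since $\mu_\ell\le\eta/40+6\kappa/(\eta^2a)\le\eta/20$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Set
\[
\gamma=\frac1{4\kappa},\quad T=\Bigl\lceil\frac{15}{\gamma\eta}\Bigr\rceil,\quad J=\Bigl\lceil\frac{4(T+1)}\eta\Bigr\rceil,\quad s=(2\ell+1)\bigl((J+2)(\ell+1)\bigr)^T.
\]
Starting from the given coloring $\phi_0$, we construct $\phi_1,\dots,\phi_T$. Let $L_i(u)$ be the set of colors that at most $J$ neighbors of $u$ have held in the course of $\phi_0,\dots,\phi_i$. Then $L_{i+1}(u)\subseteq L_i(u)$ and $|L_i(u)|\ge q-(T+1)\Delta/J\ge q-\eta\Delta/4$. We obtain $\phi_{i+1}$ by shifting pairwise compatible chains of length $\ell$, defined with respect to $\phi_i$ and $L_i$.

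\smallskip
\noindent\emph{No small augmentation appears.}
Let $\psi$ be an $L_{i+1}$-augmentation of $\phi_{i+1}$, differing from it on a set $Z$. Call a shifted chain \emph{relevant} if it contains a vertex of $Z$, or a neighbor $y$ of a vertex $u\in Z$ such that $\phi_i(y)=\psi(u)$ is a color. By the definition of the lists, at most $(J+1)|Z|$ chains are relevant. Obtain $\psi'$ from $\psi$ by restoring $\phi_i$ on all other shifted chains.

Outside $Z$, the map $\psi'$ agrees with the coloring obtained from $\phi_i$ by shifting only the relevant chains. On $Z$ it agrees with $\psi$, and no restored vertex has the color of a neighbor in $Z$. So $\psi'$ is proper. It has as many holes as $\psi$, and differs from $\phi_i$ only on $Z$ and on the relevant chains. It is thus an $L_i$-augmentation of $\phi_i$ of size at most $(J+2)(\ell+1)|Z|$. By the choice of $s$, no $\phi_i$ has an $L_i$-augmentation of size at most $2\ell+1$. Hence Lemma~\ref{lem:chains} applies at every step.

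\smallskip
\noindent\emph{One step.}
Each hole becomes active with probability $\gamma$, and then draws a chain from its distribution. A drawn chain is shifted if it is compatible with all chains drawn by holes with smaller identifiers. Fix a vertex $v$ and let $A$ be the set of holes in $N(v)$. Each bound below fails with probability $e^{-\Omega(\Delta)}$.

By Lemma~\ref{lem:chains}(a) and the Chernoff bound, at most $\gamma\eta\Delta/10$ drawn chains end in $N(v)$.

Suppose that $|A|\ge\eta\Delta/2$. For a hole $h$, let $Y_h$ be the weight of the chains starting in $A$ that are incompatible with the chain drawn by $h$, with $Y_h=0$ if $h$ is inactive. By Lemma~\ref{lem:chains}(b), these independent variables lie in $[0,\kappa]$ and their sum has expectation at most $\gamma\kappa|A|=|A|/4$. So $\sum_hY_h\le|A|/2$. Reveal the choices in the order of the identifiers. For $h\in A$, let $p_h$ be the conditional probability, just before its turn, that a chain from $h$ is shifted. Then
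\[
\sum_{h\in A}p_h\ge\gamma\Bigl(|A|-\sum_hY_h\Bigr)\ge\gamma|A|/2.
\]
By Azuma's inequality, at least $\gamma|A|/3\ge\gamma\eta\Delta/6$ holes of $A$ are shifted.

These events depend only on the holes within distance $2\ell+2$ of $v$, so the dependency degree is $\Delta^{O(\ell)}$. By Theorem~\ref{thm:lll} we can make the bounds hold for all $v$. The number of holes in $N(v)$ then drops by at least $\gamma\eta\Delta/15$ if it was at least $\eta\Delta/2$, and stays below $\eta\Delta$ otherwise. After $T$ steps it is at most $\eta\Delta$.
\end{proof}

\section{Graphs with chromatic number close to the maximum degree}\label{sec:main}

We begin with the lower bound, which shows where the quantity $k^2/\Delta$ comes from.

\subsection{The lower bound}

The hard instances of~\cite{EHK98,BE19} use a stable set joined to a $(c-1)$-clique to imitate one vertex of degree about $k^2$. We share this capacity among $t=\Theta(k^2/\Delta)$ imitated vertices of degree $O(\Delta)$. An extra color can then spoil only one of the $t$. The main point is to encode $3$-colorability in a graph of degree $O(c)$, in a way that survives both a linear number of extra colors and the loss of a constant fraction of the vertices.

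\begin{lem}\label{lem:partitions}
Let $D=10^5$ and let $c$ be sufficiently large. There are a set $E$ of $Dc$ \emph{points} and maps $f_1,f_2,f_3\colon E\to[c]$, all of whose fibers have $D$ points, such that for $i\ne j$:
\begin{itemize}
\item[(a)] a fiber of $f_i$ and a fiber of $f_j$ share at most two points;
\item[(b)] $|f_i^{-1}(A)\cap f_j^{-1}(B)|\ge Dc/200$ for all $A,B\subseteq[c]$ of size at least $c/10$.
\end{itemize}
\end{lem}

\begin{proof}
Let $E=[c]\times[D]$ and $f_i(x,a)=\pi_{i,a}(x)$, where the $\pi_{i,a}$ are independent uniform permutations of $[c]$. Property (a) fails with probability at most $3c^2D^3c^{-3}$. The quantity in (b) is a sum of independent hypergeometric variables, with mean at least $Dc/100$. So (b) fails with probability at most $3\cdot4^ce^{-Dc/800}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $C_0=\sqrt{42D}$, $m=\lceil20D\Delta/k\rceil$, and $t=\lfloor k/(2m)\rfloor$. Then $k^2/(84D\Delta)\le t\le c/3$. With $\eps_0=1/(84000D)$ we have $c'-c\le t/1000$.

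Call two points \emph{related} if some $f_i$ has the same value on both. Each point is related to fewer than $3D$ others. So $E$ splits into $3D$ sets of pairwise unrelated points, and hence into at most $Dc/t+3D\le2Dc/t$ \emph{groups} of at most $t$ pairwise unrelated points.

Let $H$ be a graph of maximum degree at most $4$. Define a graph $\widehat H$ on $V(H)\times E$ as follows.
\begin{itemize}
\item Join $(u,x)$ and $(u,y)$ if $x$ and $y$ are unrelated.
\item For $uv\in E(H)$, join $(u,x)$ and $(v,y)$ if $f_i(x)\ne f_j(y)$ for all $i\ne j$.
\end{itemize}
This graph has maximum degree at most $5Dc$.

We now define $G$. For each $u\in V(H)$ and each group $\Gamma$, take a complete $c$-partite graph. It has one part $P(u,x)$ of size $m$ for each $x\in\Gamma$, and its other parts are single vertices. For each edge of $\widehat H$ whose two parts lie in different multipartite graphs, add one edge between these parts. Spread the added edges evenly over the vertices of each part. The maximum degree of $G$ is at most $c-1+tm+\lceil5Dc/m\rceil\le c-1+k=\Delta$.

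Suppose that $\sigma$ is a $3$-coloring of $H$. Give $P(u,x)$ the color $f_{\sigma(u)}(x)$. This respects the edges of $\widehat H$, and the single vertices of each multipartite graph can take its remaining colors. So $G$ is $c$-colorable.

Conversely, consider a $c'$-coloring of $G$. In each multipartite graph, at most $c'-c$ parts fail to be monochromatic. Fix $u\in V(H)$, and give each point $x$ the color of $P(u,x)$ if this part is monochromatic. At least $0.998Dc$ points are colored, and points with the same color are related.

We claim that a set $I$ of pairwise related points lies in one fiber, or has at most $12$ points. Suppose that it lies in no fiber. For any fiber $\Phi$, pick $y\in I\setminus\Phi$. The set $I\cap\Phi$ is covered by the fibers through $y$, so it has at most four points by Lemma~\ref{lem:partitions}(a). Since $I$ is covered by the three fibers through any of its points, the claim follows.

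Say that a color has \emph{type $i$ at $u$} if it is used on more than $12$ points, all in one fiber of $f_i$. No color has two types. Let $A_i\subseteq[c]$ index the fibers that contain a color of type $i$, and let $U_i=f_i^{-1}(A_i)$. The colors with no type cover at most $12c'\le0.001Dc$ points. Hence
\[
|U_1\cup U_2\cup U_3|\ge0.997Dc\qquad\text{and}\qquad|U_1|+|U_2|+|U_3|\le Dc'\le1.001Dc.
\]
Any two of the sets $U_i$ therefore share at most $0.004Dc$ points. By Lemma~\ref{lem:partitions}(b), at most one $A_i$ has size $c/10$ or more. So exactly one has size more than $0.79c$. Let $\sigma(u)$ be its index.

Suppose that $uv\in E(H)$ and $\sigma(u)=\sigma(v)=h$. Since $2\cdot0.79c>c'$, some color has type $h$ at both $u$ and $v$. Let $I$ and $I'$ be its sets of points at $u$ and at $v$, and let $b$ be the value of $f_h$ on $I'$. Choose $x\in I$ with $f_i(x)\ne b$ for both $i\ne h$; this excludes at most four points. Then choose $y\in I'$ with $f_j(y)\ne f_i(x)$ whenever $j\ne h$ and $i\ne j$; this excludes at most eight points. Now $(u,x)$ and $(v,y)$ are adjacent in $\widehat H$, so $G$ has a monochromatic edge. This contradiction shows that $\sigma$ is a $3$-coloring of $H$.

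Part (b) follows, since $3$-colorability is \textsf{NP}-complete for maximum degree $4$~\cite{GJS76}.

For (a), let $H$ be the square of the path $v_1\dots v_N$. Its $3$-colorings have period $3$, and $n=O(N\Delta^2)$. Each $u\in V(H)$ can simulate its own multipartite graphs and read off $\sigma(u)$. So an $R$-round algorithm for $G$ gives an $(R+O(1))$-round algorithm that $3$-colors $H$. We finish with the usual indistinguishability argument~\cite{Lin92}. Take $i\approx N/4$ and $j\approx3N/4$ with $i\equiv j\pmod3$, and assign identifiers at random. After fewer than $N/20$ rounds, the outputs of $(v_i,v_j)$ have the same joint distribution as those of $(v_i,v_{j+1})$. The first two must be equal and the last two distinct, so the success probability is at most $\frac12$. Hence $R=\Omega(N)=\Omega(n/\Delta^2)$.
\end{proof}

\subsection{Overview of the proof of Theorem~\ref{thm:col}}

We take a dense decomposition with $d=\Theta(k)$. Components with many disjoint non-edges are easy, and are colored last (Lemma~\ref{lem:hollow}). Each remaining component is split into $c+O(k^2/\Delta)$ stable sets, called blocks, each sending at most $0.3\Delta$ edges out of the component (Lemma~\ref{lem:blocks}). This step undoes the construction above. It is the only one that uses the colorability of neighborhoods.

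We then perform a single random experiment, in which each component receives a random bijection from its blocks to the colors. The experiment creates repeated colors around the sparse vertices (Lemma~\ref{lem:slack}). It also creates about $k$ conflicts per component, which is too many to repair with new colors. So we cut the colors into short intervals and repair the conflicts inside each interval. This fails with probability a large power of $k/\Delta$ (Lemma~\ref{lem:good}), and the few blocks for which it fails get new colors (Lemma~\ref{lem:left}).

\subsection{Proof of Theorem~\ref{thm:col}}

Each vertex first tests its closed neighborhood, so assume that all of them are $c$-colorable. Replace $k$ by $\max\{k,\lceil\sqrt\Delta\rceil\}$. We now have $k\ge\sqrt\Delta$ and $\Delta+1-k\le c\le\Delta+1$, and we aim for $c+O(k^2/\Delta)$ colors.

We choose constants in this order: a large integer $r$; then $\delta=1/(200r)$ and $p=10^{-3}$; then a large integer $K$; and finally a small $\rho_0>0$. Implicit constants may depend on $r$ and $K$. Let $\rho=k/\Delta$. If $\rho>\rho_0$, a greedy $(\Delta+1)$-coloring is good enough. So assume that $\rho\le\rho_0$, which also makes $\Delta$ large.

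Apply Lemma~\ref{lem:decompo} with $d=Kk$. Adapting the terminology of~\cite{BE19}, call a dense component \emph{hollow} if it contains $5k$ disjoint non-edges. The next lemma is a variant of~\cite[Lemma~3.2]{BE19}.

\begin{lem}\label{lem:hollow}
Any coloring of the vertices outside the hollow components extends to $G$, using colors from $[c]$, in $\poly(\log\log n)$ rounds w.h.p.
\end{lem}

\begin{proof}
In each hollow component $X$, fix $5k$ disjoint non-adjacent pairs. By (D3), each pair has at most $\Delta/2$ neighbors outside $X$. So the pairs, each treated as a single vertex, can be colored greedily.

Each pair has at least $3\Delta/2-|X|\ge\Delta/2-4d$ common neighbors in $X$. Let $z$ be the number of vertices of $X$ adjacent to both ends of at least $k$ pairs. Then $5kz+k|X|\ge5k(\Delta/2-4d)$, so $z\ge0.3\Delta-5d$. At least $0.3\Delta-6d$ of these vertices are uncolored; call this set $Z$. By (D1) and (D3), every vertex of $X$ has at least $\Delta/20-10d\ge k$ neighbors in $Z$. We can therefore color the uncolored vertices of all the sets $X\setminus Z$ greedily. Finally we color the sets $Z$ greedily, as each of their vertices sees $k$ repeated colors.
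\end{proof}

From now on we ignore the hollow components, and \emph{component} means a dense component that is not hollow.

\begin{lem}\label{lem:blocks}
Every component $X$ can be partitioned into $c+O(k^2/\Delta)$ stable sets, called \emph{blocks}, each sending at most $0.3\Delta$ edges out of $X$. All but at most $10k$ blocks are \emph{small}, meaning that they consist of a single vertex with at most $9d$ neighbors outside $X$.
\end{lem}

\begin{proof}
Removing a maximal set of disjoint non-edges from $X$ leaves a clique $W$ with $|X\setminus W|<10k$. Let $B_1$ be the set of vertices of $X\setminus W$ with at least $20k$ non-neighbors in $W$, and let $B_0=X\setminus(W\cup B_1)$. Each vertex of $W\cup B_0$ has at least $|W|-20k\ge\Delta-9d$ neighbors in $X$, and so at most $9d$ outside.

There are at most $200k^2$ non-edges between $B_0$ and $W$. So some $v\in W$ has at most $400k^2/\Delta$ non-neighbors in $B_0$. Make each of them a class on its own. The rest of $W\cup B_0$ lies in $N[v]$, so it splits into at most $c$ stable classes.

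At most $|B_0|$ vertices of $W$ share their class with another vertex. We can thus add each vertex of $B_1$ to a different singleton class, consisting of one of its non-neighbors in $W$. Each resulting pair sends at most $\Delta/4+9d\le0.3\Delta$ edges out of $X$.

The classes meeting $B_0$ have at most $20k$ vertices in total. Cut them into as few pieces as possible, each with at most $\lfloor\Delta/(30d)\rfloor$ vertices. This adds $O(kd/\Delta)$ classes, and each piece sends at most $0.3\Delta$ edges out of $X$. Every block contained in $W$ is small, and the lemma follows.
\end{proof}

Let $q=c+O(k^2/\Delta)$ be the bound in Lemma~\ref{lem:blocks}, so that $c\le q\le1.01\Delta$. Add dummy small blocks, with no edges, until each component has exactly $q$ blocks.

We build a graph $F$ on the sparse vertices and the blocks. Contract each block into a vertex, and make the blocks of each component into a clique. A neighbor of a block is \emph{external} if it is not a block of the same component. A \emph{big neighbor} of a component $X$ is a vertex outside $X$ that is adjacent to at least $\delta\Delta$ small blocks of $X$. Finally, for each $X$, join every two big neighbors of $X$.

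By (D2), each component has at most $8d/\delta$ big neighbors. Each vertex is a big neighbor of at most $1/\delta$ components, and a small block is a big neighbor of none. So the last step adds at most $8d/\delta^2\le\delta\Delta/10$ edges at each vertex, and none at small blocks. We record the consequences.
\begin{itemize}
\item[(F1)] $F$ has maximum degree at most $1.4\Delta$. Each block has at most $0.31\Delta$ external neighbors, and each small block has at most $9d$.
\item[(F2)] At most $8d\Delta$ edges join the small blocks of a component $X$ to external neighbors. Each vertex outside $X$ is adjacent to at most $3\Delta/4$ small blocks of $X$.
\end{itemize}

For $v\in S$, let $N_v$ be the set of vertices of $F$ that are, or contain, a neighbor of $v$ in $G$. Call $v$ \emph{crowded} if $|N_v|>\Delta-k$.

\begin{lem}\label{lem:nonedges}
If $v$ is crowded, then $N_v$ contains at least $\delta d\Delta/32$ pairs that are non-adjacent in $F$.
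\end{lem}

\begin{proof}
Suppose first that $N_v$ contains at least $\delta\Delta/2$ blocks of one component $X$. At least $\delta\Delta/4$ of them are small. By (D3), $N_v$ also contains at least $\Delta/5$ vertices outside $X$. By (F2), there are at least $\delta\Delta^2/20-8d\Delta\ge\delta d\Delta$ non-edges between these two sets.

Now suppose that there is no such component. Call $x\in N_v$ \emph{special} if it is a block or a big neighbor of some component. A block has at most $\delta\Delta/2+0.31\Delta$ neighbors in $N_v$. A sparse big neighbor has degree at most $\Delta+\delta\Delta/10$ in $F$, and at least $\delta\Delta/2$ of its neighbors lie outside $N_v$. In both cases $x$ has at least $\delta\Delta/4$ non-neighbors in $N_v$. We are done if there are at least $d/4$ special vertices.

Otherwise, $N_v$ has at least $\Delta-d/2$ non-special vertices. They induce the same graph in $F$ as in $G$. They form at least $\binom\Delta2-d\Delta/2$ pairs, of which at most $\binom\Delta2-d\Delta$ are edges, as $v$ is sparse.
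\end{proof}

\subsubsection*{The random experiment}
All the following choices are independent. Each component chooses a uniform bijection from its blocks to $[q]$. Each sparse vertex chooses a uniform color in $[q]$. We call these colors \emph{tentative}. Each vertex of $F$ becomes \emph{active} with probability $p$. An active vertex is \emph{fixed} if no active neighbor in $F$ has the same tentative color. Fixed vertices will keep their colors.

To \emph{expose} a color is to reveal which vertices have it and which of them are active. Suppose that at most $q/100$ colors have been exposed. The other vertices are then distributed as in the same experiment, run with the $q'\ge0.99q$ remaining colors. Let $Q$ be a set of unexposed colors, and let $\theta=|Q|/q'\le1.03|Q|/\Delta$. Then for every set $I$ of vertices,
\begin{equation}\label{eq:product}
\Pr(\text{all vertices of $I$ have their tentative color in $Q$})\le\theta^{|I|}.
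\end{equation}
This remains true if we also condition on some vertices outside $I$ having their color in $Q$. Thus Theorem~\ref{thm:chernoff} applies to such events.

\begin{lem}\label{lem:slack}
Let $v$ be crowded. With probability $1-e^{-\Omega(k)}$, at least $k$ colors appear on two fixed vertices of $N_v$.
\end{lem}

\begin{proof}
Let $\lambda=\lfloor\delta d/32\rfloor$, and choose $\lambda\Delta$ non-adjacent pairs in $N_v$. Expose the first $\lfloor q/100\rfloor$ colors one at a time. A pair is \emph{alive} as long as neither of its vertices has an exposed color. Apply Theorem~\ref{thm:chernoff}, weighting each vertex by the number of chosen pairs containing it, divided by $\Delta$. It shows that at least half of the pairs stay alive to the end, except with probability $e^{-\Omega(\lambda)}$.

Consider the exposure of color $i$ while at least half of the pairs are alive. For an alive pair $\{u,w\}$, consider the event that $u$ and $w$ are active with color $i$, and that no other vertex of $N_v\cup N_F(u)\cup N_F(w)$ is. The vertices $u$ and $w$ are not blocks of the same component, so their colors are independent. The event has probability at least
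\[
(p/q)^2\,(1-3.8\Delta p/q')\ge p^2/(2q^2).
\]
These events are disjoint for different pairs, and each of them makes $u$ and $w$ fixed. So color $i$ succeeds with conditional probability at least $p^2\lambda/(5q)$. The sum of these bounds over the exposed colors is at least $p^2\lambda/600\ge2k$, by the choice of $K$. Comparison with a binomial variable completes the proof.
\end{proof}

Let $L=\lceil\rho^{-1/4}\rceil$, and partition $[q]$ into \emph{palettes} having between $L$ and $2L$ colors each. For a palette $Q$ of size $s$, let $F_Q$ be the set of vertices whose tentative color is in $Q$. The $s$ blocks of a component $X$ that lie in $F_Q$ form a \emph{cell} $A$. Let $Y(A)$ be the set of external neighbors in $F_Q$ of the small blocks of $A$. The cell $A$ is \emph{good} if the following hold, and \emph{bad} otherwise.
\begin{itemize}
\item[(G1)] At most $s/100$ blocks of $A$ are active or not small.
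\item[(G2)] Each block of $A$ has at most $0.4s$ external neighbors in $F_Q$.
\item[(G3)] $|Y(A)|<r$.
\item[(G4)] Each $y\in Y(A)$ is adjacent to at most $0.8s$ small blocks of $A$, and to at most $2\delta s$ of them if $y$ is not a big neighbor of $X$.
\end{itemize}
Whether $A$ is good is determined by exposing the colors of $Q$.

\begin{lem}\label{lem:good}
Condition on the exposure of at most $q/100$ colors outside $Q$, and on a given block $x$ of $X$ lying in $F_Q$. Then the cell $A$ containing $x$ is bad with probability at most $\rho^{r/4}$.
\end{lem}

\begin{proof}
We use \eqref{eq:product} and Theorem~\ref{thm:chernoff}, noting that $\theta\le1.03s/\Delta$ and $q\theta\le2s$.

Apart from $x$, the count in (G1) has mean at most $\theta(pq+10k)\le s/500$. So (G1) fails with probability $e^{-\Omega(s)}$.

For (G2), the external neighbors of a block are independent of the bijection of $X$, and on average at most $0.31\Delta\theta\le0.32s$ of them lie in $F_Q$. Summing over the blocks that may lie in $A$ gives a failure probability of at most $(1+q\theta)e^{-\Omega(s)}$.

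For (G4), consider the edges $by$ where $b$ is a small block of $X$ and $y$ is external. The expected number of them with both ends in $F_Q$ is at most $9d\theta+8d\Delta\theta^2=O(\rho s^2)\le1$. Condition on one such edge having both ends in $F_Q$. The number of small blocks of $A$ adjacent to $y$, other than $b$ and $x$, has mean at most $0.78s$ by (F2). The mean is at most $1.03\delta s$ if $y$ is not a big neighbor. So (G4) fails with probability $e^{-\Omega(s)}$.

If (G3) fails, there are such edges $b_1y_1,\dots,b_ry_r$ inside $F_Q$, with distinct $y_i$. We take a union bound, choosing them in order. The block $b_i$ is either one of the at most $r$ blocks already known to be in $A$, or a new block, which costs a factor $\theta$. There are then at most $9d$ choices for $y_i$, each costing a factor $\theta$. The total is at most
\[
\bigl((r+q\theta)\cdot9d\theta\bigr)^r=\bigl(O(\rho s^2)\bigr)^r=\bigl(O(\rho^{1/2})\bigr)^r.
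\]
Since $s\ge\rho^{-1/4}$ and $\rho$ is small, the four bounds add up to at most $\rho^{r/4}$.
\end{proof}

\begin{lem}\label{lem:left}
Let $b$ be a block. With probability at least $1-2\Delta^{1-r/40}$, at most $k^2/\Delta$ neighbors of $b$ in $F$ lie in bad cells.
\end{lem}

\begin{proof}
If $\rho\le\Delta^{-1/10}$, then by Lemma~\ref{lem:good} the probability that any neighbor lies in a bad cell is at most $1.4\Delta^{1-r/40}$. So assume that $\rho>\Delta^{-1/10}$. Then $L\le\Delta^{1/40}+1$ and $k^2/\Delta=\rho^2\Delta\ge\Delta^{4/5}$.

Let $Z_Q$ be the number of neighbors of $b$ in bad cells with palette $Q$, and let $t=\lceil\log^2\Delta\rceil$. Given the exposure of fewer than $t$ other palettes, Lemma~\ref{lem:good} gives $\Exp\,Z_Q\le1.4\Delta\theta\rho^{r/4}\le2|Q|\rho^{r/4}$. Let $M$ be the sum of $Z_{Q_1}\cdots Z_{Q_t}$ over all sequences of $t$ distinct palettes. Exposing the palettes of a sequence in order, we get $\Exp\,M\le(2q\rho^{r/4})^t$.

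By Theorem~\ref{thm:chernoff}, except with probability $e^{-\Omega(\Delta^{1/10})}$, no set $F_Q$ contains more than $\Delta^{1/10}$ neighbors of $b$. In that case, $\sum_QZ_Q>\rho^2\Delta$ implies
\[
M\ge(\rho^2\Delta-t\Delta^{1/10})^t\ge(\rho^2\Delta/2)^t.
\]
By Markov's inequality this has probability at most $(5\rho^{r/4-2})^t\le2^{-t}$. Both error terms are smaller than any fixed power of $1/\Delta$.
\end{proof}

Take one random variable for each component and one for each sparse vertex. The events in Lemmas~\ref{lem:slack} and~\ref{lem:left} depend only on variables within an absolutely bounded distance in $G$. So the dependency degree is at most $\Delta^{C_1}$, where $C_1$ does not depend on $r$. We choose $r>40(1000C_1+2)$. Theorem~\ref{thm:lll} then finds an outcome in which the conclusions of both lemmas hold everywhere.

\subsubsection*{Completing the coloring}
The fixed vertices keep their tentative colors, and all other vertices are uncolored. We color them in five steps. In the first two, each block receives a color from its own palette.

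\begin{enumerate}
\item Call an uncolored block of a good cell $A$ \emph{early} if it is not small, or if it is adjacent to a small block in $Y(A)$. Small blocks are not big neighbors. So by (G1), (G3) and (G4), at most $s/100+2r\delta s=s/50$ blocks of $A$ are fixed or early. By (G2), an early block has at most $0.42s$ neighbors in $F_Q$ that are fixed or early. We color the early blocks greedily.

\item The remaining blocks of the good cells are small, and none has a small external neighbor with the same palette. So the good cells can be completed independently of each other. A good cell $A$ has $s'\ge0.98s$ uncolored blocks, and $s'$ colors of its palette are not yet used on it. By (G3), each of these blocks sees fewer than $r$ of these colors. The big neighbors of the component form a clique in $F$, so each color appears on at most one of them. By (G3) and (G4), each color is then seen by at most $0.8s+2r\delta s=0.81s$ of the blocks, and is available to at least $r$ of them.

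Hall's condition follows. A non-empty set of at most $s'-r$ blocks has at least $s'-r$ available colors, and every color is available to some member of a larger set. We complete $A$ with a perfect matching between blocks and colors.

\item The blocks that are still uncolored lie in bad cells. By Lemma~\ref{lem:left}, we can color them greedily with $\lfloor k^2/\Delta\rfloor+1$ new colors. Each vertex of a component now takes the color of its block.

\item We color the uncolored sparse vertices greedily in $G$, with colors from $[c]$. For such a vertex $v$, the number of distinct colors on $N_v$ plus the number of holes in $N_v$ is at most $\Delta-k<c$. This is immediate if $v$ is not crowded, and follows from Lemma~\ref{lem:slack} otherwise.

\item We color the hollow components using Lemma~\ref{lem:hollow}.
\end{enumerate}

We have used at most $q+k^2/\Delta+1=c+O(k^2/\Delta)$ colors. The algorithm consists of one application of Theorem~\ref{thm:lll}, a constant number of applications of Theorem~\ref{thm:list}, and $O(1)$ further rounds. This proves Theorem~\ref{thm:col}.\hfill$\Box$

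\subsection{Relation to earlier proofs}

Several ingredients of the last proof come from Molloy and Reed~\cite{MR14}: setting hollow components aside, contracting color classes, joining the big neighbors of a component, and coloring cliques by random permutations. Bamas and Esperet~\cite{BE19} showed how to carry them out locally. Random splitting into subproblems with disjoint palettes is also a known technique; see for instance~\cite{HMN22}. What we add is the splitting of color classes in Lemma~\ref{lem:blocks}, which extends the method beyond $k\approx\sqrt\Delta$, and the repair inside short palettes. The latter replaces the long semi-random process of~\cite{MR14,BE19} by one application of the Local Lemma. Hardness of approximate coloring goes back to Garey and Johnson~\cite{GJ76}; the point of our reduction is that it is local and keeps the degree proportional to the number of colors.

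\section{Concluding remarks}\label{sec:conc}

Colorings are locally checkable, so the derandomization of~\cite{GHK18,RG20} turns Theorems~\ref{thm:col} and~\ref{thm:clique} into deterministic algorithms running in $\poly(\log n)$ rounds. For fixed $\Delta$, the proof of Theorem~\ref{thm:col} also gives a sequential polynomial-time algorithm, through~\cite{MT10}. Together with Theorem~\ref{thm:sharp}(b), this shows that $\Theta(k^2/\Delta)$ is also the best additive error achievable in polynomial time in this range, unless $\textsf{P}=\textsf{NP}$.

The constants in Theorems~\ref{thm:col} and~\ref{thm:sharp} are far apart. Is there a sharp threshold $(a+o(1))k^2/\Delta$ when $\sqrt\Delta\ll k\ll\Delta$? If so, is the constant $a$ the same in the distributed and sequential settings?

When $\Delta-\omega$ is linear in $\Delta$, the only step of Theorem~\ref{thm:clique} that takes more than $\poly(\log\log n)$ rounds is Lemma~\ref{lem:opt}. One augmentation can create another, and we do not know how to avoid long cascades of this kind. Finally, our method does not reach the exact bound in Reed's conjecture. It needs a surplus of colors both to disperse the holes and to color them at the end.

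\end{document}
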